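\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}\newcommand{\GG}{\mathbb G}
\newcommand{\dd}{\mathrm d}\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\mathsf g}\newcommand{\sh}{\mathsf h}
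\newcommand{\se}{\mathsf e}\newcommand{\sa}{\mathsf a}
\newcommand{\sV}{\mathsf V}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Perfect screening in the Coulomb gas]{On perfect screening in the\\ two-dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B21, 81T08, 60G57, 35Q41}
\keywords{Two-component plasma, sine-Gordon model, weighted Cauchy--Riemann operators, Gaussian multiplicative chaos}

\begin{abstract}
We prove that the planar gas of point charges $\pm1$ screens external charges perfectly at every activity and every coupling $0<\Gamma<2$, which is the whole range where the gas is stable. We deduce the Stillinger--Lovett condition, a central limit theorem for the charge, and the localization of the massless sine-Gordon field for all $0<\beta<4\pi$. The proof rests on Cauchy--Riemann systems with random weights, which are massive Dirac equations written in another gauge.
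\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The two-component plasma is a gas of point charges $q_i=\pm1$ in the plane with Boltzmann weight
\[\prod_{i<k}|x_i-x_k|^{\Gamma q_iq_k}\,.\]
It is stable against the collapse of opposite charges exactly when $\Gamma<2$. It has long been expected to be a conductor in all of this range: an external charge, even a fractional one, should be cancelled by a cloud of particles. In the language of field theory, the massless sine-Gordon field at $\beta=2\pi\Gamma$ should have bounded fluctuations. To our knowledge this had been proved only for small $\Gamma$ \cite{Ya} and for the renormalized model at the solvable endpoint $\Gamma=2$ \cite{BW}.

We prove it for every $\Gamma\in(0,2)$. In particular, the charge structure factor of the infinite gas satisfies
\[S(p)=\frac{|p|^2}{2\pi\Gamma}+\mathscr O(|p|^4)\,,\qquad p\to0\,.\]
This is the perfect screening condition of Stillinger and Lovett \cite{SL}. No clustering hypothesis is made.

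The guiding idea comes from the study of the Dirichlet--Pauli operator by Barbaroux, Le Treust, Raymond and Stockmeyer \cite{BLRS}. They trade a magnetic field for exponential weights on the Cauchy--Riemann operator, and then split a solution into a holomorphic part and an error controlled by the energy. We meet such weights, random and very singular, in the Coulomb gas. Since they are only a magnetic field in disguise, they cannot destroy the mass responsible for screening at $\Gamma=2$.

\subsection{Setting}
We identify $\RR^2$ with $\CC$. The following is in force throughout.

\begin{assumption}\label{as}
The coupling satisfies $0<\Gamma<2$ and the activity $z$ is positive.
\end{assumption}

\begin{notation}
A configuration is a finite family $\omega=(x_i,q_i)_{1\leq i\leq n}$ with $x_i\in\CC$ and $q_i=\pm1$. For a function $w$ and a bounded Borel set $\Lambda$, we write
\[Q(w)=\sum_iq_iw(x_i)\,,\qquad
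\int_\Lambda\Phi\,\dd\omega=\sum_{n\geq0}\frac1{n!}\sum_{q\in\{\pm1\}^n}\int_{\Lambda^n}\Phi\,\dd x\,.\]
We set $\sg(x,y)=-\log|x-y|$. For a kernel $V$ and measures $f,f'$, we let $Vf=\int V(\cdot,y)f(\dd y)$ and $V(f,f')=\int Vf\,\dd f'$. A measure is \emph{neutral} if its total mass is zero. Test functions are real, and $\|\cdot\|$ is the norm of $L^2(\RR^2)$.
\end{notation}

\begin{definition}
The Coulomb gas in $\Lambda$ is the probability measure
\[\PP_\Lambda(\dd\omega)\propto\one_{\{\sum q_i=0\}}\,z^n\prod_{i<k}|x_i-x_k|^{\Gamma q_iq_k}\,\dd\omega\,.\]
For a neutral external charge $f\in\mathscr C_0^\infty(\RR^2)$, we let
\[F_\Lambda(f)=e^{-\frac\Gamma2\sg(f,f)}\,\EE_\Lambda e^{-\Gamma Q(\sg f)}\,.\]
Thus $-\log F_\Lambda(f)$ is the free energy needed to immerse $f$ in the gas.
\end{definition}

\subsection{Results and earlier work}
\subsubsection{Main theorem}

\begin{theorem}\label{th.main}
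Under Assumption \ref{as}, there is $c_\Gamma>0$, depending only on $\Gamma$, with the following property. Let $\ell=c_\Gamma z^{-2/(4-\Gamma)}$. For every neutral $f\in\mathscr C_0^\infty(\RR^2)$, the quantity $F_\Lambda(f)$ increases to a limit $F(f)$ as $\Lambda\uparrow\RR^2$, and
\[\exp\big(-\pi\Gamma\ell^2\|f\|^2\big)\leq F(f)\leq1\,.\]
\end{theorem}

\begin{remark}
The new statement is the lower bound. Let $f$ consist of two opposite bumps, of any charge, at distance $R$. In vacuum their energy grows like $\log R$. In the gas, their free energy is bounded uniformly in $R$.
\end{remark}

\begin{corollary}\label{cor.gas}
Let $w\in\mathscr C_0^\infty(\RR^2)$. As $\Lambda\uparrow\RR^2$, the variable $Q(w)$ converges in law, with all its exponential moments. The limit has the following properties.
\begin{enumerate}[\rm (i)]
\item We have
\[\frac{\|\nabla w\|^2-\ell^2\|\Delta w\|^2}{4\pi\Gamma}\leq\log\EE\, e^{Q(w)}\leq\frac{\|\nabla w\|^2}{4\pi\Gamma}\,.\]
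\item As $R\to\infty$, $Q(w(\cdot/R))$ converges in law to a centered Gaussian variable of variance $\|\nabla w\|^2/(2\pi\Gamma)$.
\item There is a function $S$, independent of $w$, such that $\EE\, Q(w)^2=(2\pi)^{-2}\int|\hat w|^2S\,\dd p$ and
\[0\leq1-\frac{2\pi\Gamma}{|p|^2}S(p)\leq\ell^2|p|^2\,.\]
\end{enumerate}
\end{corollary}

We turn to the sine-Gordon model. Let $\beta=2\pi\Gamma$ and $m>0$. Let $\varphi$ be the Gaussian field of covariance $(-\Delta+m^2)^{-1}$, and $\varphi_\eps$ its average on circles of radius $\eps$. We weight its law by
\[\exp\Big(2z\,\eps^{-\beta/4\pi}\int_\Lambda\cos\big(\sqrt\beta\,\varphi_\eps\big)\dd x\Big)\]
and normalize. The limit $\eps\to0$, followed by $\Lambda\uparrow\RR^2$, defines an even, Euclidean invariant and reflection positive state $\langle\cdot\rangle_m$, see \cite{Fr,FP}. Let $G_m(x)=\langle\varphi(0)\varphi(x)\rangle_m$.

\begin{corollary}\label{cor.SG}
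For all $\beta\in(0,4\pi)$, $z>0$ and $m>0$,
\[\widehat G_m(p)\leq\frac1{|p|^2+\ell^{-2}}\,,\qquad\int_{\RR^2}G_m\leq\ell^2\,,\qquad0\leq G_m(x)\leq\frac{\ell^2}{\pi|x|^2}\,.\]
In particular, the field itself, and not only its gradient, is tight as $m\to0$. Every limit breaks the symmetry $\varphi\mapsto\varphi+2\pi/\sqrt\beta$.
\end{corollary}

\begin{remark}
One also expects exponential decay of correlations, that is, Debye screening in the strong sense. We do not prove this. We obtain a finite susceptibility and integrable decay.
\end{remark}

\subsubsection{Comparison with the literature}
\begin{enumerate}[\rm i.]
\item Stability for $\Gamma<2$ is proved in \cite{Fr,GP}. The monotonicity in $\Lambda$ and the bound $F\leq1$ go back to Fr\"ohlich and Park \cite{FP}. They do not distinguish a conductor from a dielectric. Indeed, they also hold for the lattice gas at large $\Gamma$, which does not screen \cite{FS}.
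\item Brydges \cite{Br} and Brydges and Federbush \cite{BF} proved Debye screening by cluster expansions. Yang \cite{Ya} treated planar point charges, with Dirichlet boundary conditions. This gives exponential decay, but only for sufficiently small $\Gamma$.
\item The case $\Gamma=2$ was solved by Gaudin \cite{Ga} and by Cornu and Jancovici \cite{CJ}. Bauerschmidt and Webb \cite{BW} proved localization and exponential decay for the massless sine-Gordon model at $\beta=4\pi$. Corollary \ref{cor.SG} gives localization on the whole interval below this point. The exact formulas of \cite{ST} for $\Gamma<2$ rely on integrability arguments which are not rigorous.
\item The usual derivations of the Stillinger--Lovett condition assume decay of correlations, see \cite{Ma}. Central limit theorems are known for the one-component plasma \cite{LS,BBNY}. For two components, large deviations are studied in \cite{LSZ}. We know of no earlier central limit theorem valid for all $\Gamma<2$.
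\end{enumerate}

\subsection{Intuition and plan of the proof}
The two observations below are motivation only.

\begin{observation}\label{obs1}
At $\Gamma=2$, the gas with activity measures $\mu^\pm$ for the two species is determinantal. Its correlations are governed by the system (see \cite{CJ})
\begin{equation}\label{eq.CR}
\partial_{\bar\zeta}v=\pi u\mu^-\,,\qquad\partial_\zeta u=\pi v\mu^+\,.
\end{equation}
Suppose that $\mu^\pm=\frac M{2\pi}e^{\mp2\phi}\dd x$. By \cite[Proposition 2.1]{BLRS},
\[e^{\sigma_3\phi}\,\sigma\cdot(-i\nabla)\,e^{\sigma_3\phi}=\sigma\cdot(-i\nabla-A)\,,\qquad A=\nabla\phi^\perp\,.\]
Hence \eqref{eq.CR} says that $(e^{-\phi}v,e^\phi u)$ is annihilated by $\sigma\cdot(-i\nabla-A)+iM$. The magnetic Dirac operator is self-adjoint, so its resolvent at $-iM$ decays at a rate independent of $\phi$. This uniformity is familiar from the work of Vafa and Witten \cite{VW}.
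\end{observation}

\begin{observation}\label{obs2}
Averaging over a logarithmically correlated Gaussian $\phi$ lowers the coupling from $2$ to any $\Gamma<2$. This is a probabilistic form of Coleman's correspondence \cite{Co}; see \cite{HL} for related computations. However, $\mu^\pm$ then become mutually singular chaos measures, and the bare mass $M$ vanishes.
\end{observation}

The task is to recover a mass from these singular weights. In Section \ref{sec.up}, correlation inequalities reduce the problem to a gas living on small disks, with coupling $\Gamma$ at short distance and coupling $2$ between different disks. In Section \ref{sec.gauge}, we write this gas as an average of determinantal gases and bound the random weights. Section \ref{sec.CR} contains a deterministic decay estimate for \eqref{eq.CR}, which replaces Observation \ref{obs1}. Section \ref{sec.low} concludes by the law of total variance. Unless stated otherwise, constants depend only on $\Gamma$.

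\section{Upper bounds and a comparison gas}\label{sec.up}

\begin{notation}
For $j\in\ZZ^2$, we let
\[S_j=j+[-\tfrac12,\tfrac12]^2\,,\qquad B_j=\{|x-j|<\tfrac14\}\,,\qquad D_j=\{|x-j|\leq\tfrac18\}\,.\]
The grid is $\GG=\bigcup_j\partial S_j$. Distances between lattice sites are taken in the maximum norm. Let $\sg_j$ be the Dirichlet Green function of $-\Delta/2\pi$ in $B_j$, extended by zero. We fix a finite set $J\subset\ZZ^2$ and put, for $I\subset J$,
\[D_I=\bigcup_{j\in I}D_j\,,\quad\sg_I=\sum_{j\in I}\sg_j\,,\quad\sh=\sg-\sg_J\,,\quad V_I=2\sh+\Gamma\sg_I\,,\quad\gamma=\sqrt{2-\Gamma}\,.\]
Let $\delta_x^\eps$ be the uniform probability measure on the circle of center $x$ and radius $\eps$. Let $\mathscr M$ be the real span of these measures and of $\mathscr C_0^\infty(\RR^2)$. For a configuration, we set
\[r_i=\tfrac14\min\Big(\tfrac14,\min_{k\neq i}|x_i-x_k|\Big)\,.\]
\end{notation}

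For neutral $f\in\mathscr M$,
\begin{equation}\label{eq.dual}
\sg(f,f)=\sup_{w\in\mathscr C_0^\infty(\RR^2)}\Big(2\int w\,\dd f-\frac1{2\pi}\|\nabla w\|^2\Big)\,.
\end{equation}
Restricting to $w$ supported in $\bigcup_{j\in J}B_j$ gives $\sg_J(f,f)$. Hence $\sh(f,f)\geq0$. The kernel $\sh$ is harmonic in each variable on each $B_j$, $j\in J$. The explicit Green function of a disk gives $0\leq\sh\leq\log6$ on $D_j\times D_j$. Note also that
\begin{equation}\label{eq.VJ}
V_J=\Gamma\sg+\gamma^2\sh=2\sg-\gamma^2\sg_J\,.
\end{equation}

Given a triple $(V,\Lambda,z)$ and $f\in\mathscr M$, consider
\[\int_\Lambda\one_{\{\int f+\sum q_i=0\}}\,z^n\exp\Big(-\sum_{i<k}q_iq_kV(x_i,x_k)-Q(Vf)-\tfrac12V(f,f)\Big)\dd\omega\,.\]
We call it $Z_\Lambda(f)$ for the triple $(\Gamma\sg,\Lambda,z)$, and $Z'_I(f)$ for the triple $(V_I,D_I,1)$. Thus $F_\Lambda=Z_\Lambda/Z_\Lambda(0)$. The \emph{comparison gas} $\PP'$ is the neutral gas associated with $(V_J,D_J,1)$, and we let $F'=Z'_J/Z'_J(0)$.

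\begin{proposition}\label{prop.comp}
Let $f\in\mathscr M$.
\begin{enumerate}[\rm (a)]
\item $Z_\Lambda(f)\leq Z_\Lambda(0)<\infty$ and $Z'_I(f)\leq Z'_I(0)<\infty$.
\item If $f$ is neutral, $F_\Lambda(f)$ is nondecreasing in $\Lambda$ and $F_\Lambda(2f)\geq F_\Lambda(f)^4$.
\item If $f$ is neutral, $z=6$ and $D_J\subset\Lambda$, then $F_\Lambda(f)\geq F'(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}[\rm i.]
\item Let $\eps<1/16$ and replace each point charge by $q_i\delta^\eps_{x_i}$. The resulting partition function has the form \eqref{eq.abs}. There, $\sV(f)=V(f,f)$ on neutral measures, $\sV=+\infty$ otherwise, and
\[\sa(\dd x)=z\,e^{\frac12V(\delta_x^\eps,\delta_x^\eps)}\one_\Lambda\,\dd x\,.\]
For our two triples, the density of $\sa$ is respectively
\[z\eps^{-\Gamma/2}\one_\Lambda\qquad\text{and}\qquad\eps^{-\Gamma/2}e^{\gamma^2\sh(x,x)/2}\one_{D_I}\leq6\eps^{-\Gamma/2}\one_{D_I}\,.\]
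By \eqref{eq.VJ}, $V_J\geq\Gamma\sg$ on neutral measures. Lemma \ref{lem.Gin} therefore gives all the assertions for $\eps>0$.
\item To let $\eps\to0$, we use Onsager's argument. By the mean value property, the pair interactions are unchanged if the $i$-th radius is increased to $\max(\eps,r_i)$. The $i$-th self-energy is then at most $\Gamma\log(1/r_i)+C$. The total energy of a neutral measure is nonnegative, and $Vf$ is locally bounded. Hence the integrand is at most $C^{n+1}\prod r_i^{-\Gamma/2}$, with $C$ depending on $f$ and on the triple, but not on $\eps$. Lemma \ref{lem.nn} and dominated convergence conclude the proof.\qedhere
\end{enumerate}
\end{proof}

The same bound shows that $n$ has exponential moments of all orders under $\PP_\Lambda$ and $\PP'$. This justifies the differentiations performed below. The next estimate is uniform in $J$.

\begin{lemma}\label{lem.loc}
Let $\omega_j$ be the part of $\omega$ lying in $D_j$. For $I\subset J$ and nonnegative functions $\Phi_j$,
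\[\EE'\prod_{j\in I}\Phi_j(\omega_j)\leq\prod_{j\in I}\int_{D_j}\Phi_j(\omega)\,6^n\prod_ir_i^{-\Gamma/2}\,\dd\omega\,.\]
\end{lemma}

\begin{proof}
Fix the charges $(x_i,q_i)$ in $D_I$ and let $f=\sum q_i\delta_{x_i}^{1/16}$. We have $V_J=V_{J\setminus I}+\Gamma\sg_I$, and $V_{J\setminus I}$ is harmonic in each variable on $B_j$ for $j\in I$. Integrating the Boltzmann weight over the other charges thus gives
\[Z'_{J\setminus I}(f)\exp\Big(\sum_i\sh(x_i,x_i)-\Gamma\sum_{i<k}q_iq_k\sg_I(x_i,x_k)\Big)\,.\]
Here $Z'_{J\setminus I}(f)\leq Z'_{J\setminus I}(0)\leq Z'_J(0)$ and $e^{\sh(x_i,x_i)}\leq6$. In each disk, with the $r_i$ computed from $\omega_j$, the positivity of $\sg_j$ on $\sum q_i\delta_{x_i}^{r_i}$ gives
\[-\sum_{i<k}q_iq_k\sg_j(x_i,x_k)\leq\frac12\sum_i\log\frac1{r_i}\,.\qedhere\]
\end{proof}

\section{Random change of gauge}\label{sec.gauge}

\subsection{The weights}
Let $(X_j)_{j\in J}$ be independent centered Gaussian fields with covariances $\sg_j$. Let $\mu^\pm$ be the multiplicative chaos measures on $D_J$ given on $D_j$ by
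\[\mu^\pm=\lim_{\eps\to0}\exp\Big(\pm\gamma X_j(\delta_x^\eps)-\tfrac{\gamma^2}2\sg_j(\delta_x^\eps,\delta_x^\eps)\Big)\dd x\,.\]
We write $\mathbf P$ for the law of $\mu=(\mu^+,\mu^-)$ and $\mathbf E$ for its expectation. Since $\gamma<\sqrt2$, the following standard facts apply \cite[Chapters 2 and 3]{BP}. The limits exist and have no atoms. The masses $\mu^\pm(D_j)$ have negative moments of all orders. Finally, for $\Phi\geq0$, Girsanov's formula reads
\begin{multline}\label{eq.Gir}
\mathbf E\int\Phi(x,\mu^+,\mu^-)\prod_{i=1}^n\mu^{q_i}(\dd x_i)\\
=\int_{D_J^n}e^{\gamma^2\sum_{i<k}q_iq_k\sg_J(x_i,x_k)}\,\mathbf E\,\Phi\big(x,e^{\gamma^2U}\mu^+,e^{-\gamma^2U}\mu^-\big)\dd x\,,
\end{multline}
where $U=\sum q_i\sg_J(x_i,\cdot)$. The case $n=1$ is the usual description of the rooted measure, and the general case follows by iteration.

Define a joint law of $(\mu,\omega)$ by
\[\widetilde\PP(\dd\mu,\dd\omega)\propto\mathbf P(\dd\mu)\,\one_{\{\sum q_i=0\}}\prod_{i<k}|x_i-x_k|^{2q_iq_k}\,\frac1{n!}\prod_i\mu^{q_i}(\dd x_i)\,.\]
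By \eqref{eq.VJ} and \eqref{eq.Gir}, the law of $\omega$ under $\widetilde\PP$ is $\PP'$. Given $\omega$, the weights have the law of $(e^{\gamma^2U}\mu^+,e^{-\gamma^2U}\mu^-)$ under $\mathbf P$. In particular, their restrictions to different disks are conditionally independent. We measure their size by
\begin{equation}\label{eq.Y}
Y_j=1+\sum_\pm\Big(\mu^\pm(D_j)+\frac1{\mu^\pm(D_j)}\Big)+\iint_{D_j\times D_j}\frac{\mu^+(\dd x)\mu^-(\dd y)}{|x-y|^2}\,.
\end{equation}

\begin{proposition}\label{prop.Y}
There exist $s,C>0$ such that, for all finite $J$ and all $I\subset J$,
\[\widetilde\EE\prod_{j\in I}Y_j^s\leq C^{|I|}\,.\]
\end{proposition}

\begin{proof}
\begin{enumerate}[\rm i.]
\item Fix $j$ and $\omega_j=(x_i,q_i)$. Let $\Pi=\prod r_i^{-2}$ and
\[w_\pm(x)=1+\sum_{q_i=\pm1}\Big(\frac{r_i}{|x-x_i|}\Big)^{\gamma^2}\one_{\{|x-x_i|<r_i\}}\,.\]
The disks in this sum are disjoint, $\gamma^2<2$, and $0\leq\sg_j\leq\sg$ on $D_j\times D_j$. Therefore
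\[e^{\pm\gamma^2U}\leq\Pi w_\pm\ \text{ on }D_j\,,\qquad\int_{D_j}w_\pm\leq C\,.\]
The $i$-th disk is at distance at least $r_i$ from the others. Since $\Gamma<2$, we get
\[\iint_{D_j\times D_j}w_+(x)w_-(y)|x-y|^{-\Gamma}\dd x\,\dd y\leq C\Pi\,.\]
\item By \eqref{eq.Gir}, $\mathbf E\mu^\pm(\dd x)=\dd x$ and $\mathbf E\mu^+(\dd x)\mu^-(\dd y)\leq C|x-y|^{\gamma^2}\dd x\,\dd y$ on $D_j\times D_j$. So, given $\omega$, the masses and the double integral in \eqref{eq.Y} have mean at most $C\Pi^3$. For the inverse masses, the Cauchy--Schwarz inequality gives
\[\Big(\int_{D_j}e^{\pm\gamma^2U}\dd\mu^\pm\Big)^{-1/2}\leq\frac1{\mu^\pm(D_j)}\Big(\int_{D_j}e^{\mp\gamma^2U}\dd\mu^\pm\Big)^{1/2}\,,\]
and the right-hand side has $\mathbf P$-mean at most $C\Pi^{1/2}$. Hence $\widetilde\EE[Y_j^{1/2}\mid\omega]\leq C\Pi^{3/2}$.
\item Choose $s>0$ with $\Gamma/2+6s<1$. Jensen's inequality yields $\widetilde\EE[Y_j^s\mid\omega]\leq C\prod r_i^{-6s}$. We conclude by conditional independence and Lemmas \ref{lem.loc} and \ref{lem.nn}.\qedhere
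\end{enumerate}
\end{proof}

\subsection{The gas at fixed weights}
Fix $\mu$ with all the $Y_j$ finite. We write $\EE_\mu$ and $\Cov_\mu$ for the conditional expectation and the bilinear conditional covariance. The operator
\[K:L^2(\mu^-)\to L^2(\mu^+)\,,\qquad Ku(x)=\int\frac{u(y)}{x-y}\,\mu^-(\dd y)\,,\]
is Hilbert--Schmidt. Scalar products are antilinear on the left.

\begin{notation}\label{not.vu}
For $\xi\notin D_J$, let $c_\xi(x)=1/(\xi-x)$. Given $\xi\in\GG$ and $(a,b)\in\{(1,0),(0,1)\}$, the system
\begin{equation}\label{eq.sys}
v=a\,c_\xi+Ku\,,\qquad u=b\,\overline{c_\xi}-K^*v
\end{equation}
has a unique solution in $L^2(\mu^+)\times L^2(\mu^-)$. We call it $(v_1,u_1)$ in the first case and $(v_2,u_2)$ in the second. With $T_+=(1+KK^*)^{-1}$ and $T_-=(1+K^*K)^{-1}$,
\[v_1=T_+c_\xi\,,\quad u_1=-K^*v_1\,,\quad u_2=T_-\overline{c_\xi}\,,\quad v_2=Ku_2\,.\]
For $\zeta\notin D_J\cup\{\xi\}$, we set
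\begin{equation}\label{eq.ext}
v(\zeta)=\frac a{\xi-\zeta}+\int\frac{u(y)\mu^-(\dd y)}{\zeta-y}\,,\qquad
\overline{u(\zeta)}=\frac b{\xi-\zeta}+\int\frac{\overline{v(x)}\mu^+(\dd x)}{\zeta-x}\,.
\end{equation}
These are the solutions of \eqref{eq.CR} with a source at $\xi$.
\end{notation}

\begin{lemma}\label{lem.prod}
Let $(v,u)$ and $(v',u')$ solve \eqref{eq.sys} with data $(a,b)$ and $(a',b')$. Let $\nu=v\overline{v'}\mu^++u\overline{u'}\mu^-$. For $\zeta\notin D_J\cup\{\xi\}$,
\[v(\zeta)\overline{u'(\zeta)}=\frac{ab'}{(\zeta-\xi)^2}+\int\Big(\frac1{\zeta-x}-\frac1{\zeta-\xi}\Big)\nu(\dd x)\,.\]
\end{lemma}

\begin{proof}
The functions $\overline{u'}$ and $v$ are the Cauchy transforms of $\overline{v'}\mu^+-b'\delta_\xi$ and $u\mu^--a\delta_\xi$. Let $k=c_\zeta-c_\zeta(\xi)$. For $x\neq y$,
\[\frac1{(\zeta-x)(\zeta-y)}=\frac{k(x)}{x-y}+\frac{k(y)}{y-x}\,.\]
Integrate against the product of the two measures, and use \eqref{eq.sys} and $k(\xi)=0$. The only mass on the diagonal is at $(\xi,\xi)$, and it gives the double pole. Fubini's theorem applies because $K$ is Hilbert--Schmidt.
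\end{proof}

\begin{lemma}\label{lem.cov}
For distinct $\xi,\zeta\in\GG$,
\begin{align*}
\Cov_\mu\big(Q(c_\xi),Q(c_\zeta)\big)&=v_1(\zeta)\overline{u_2(\zeta)}-(\zeta-\xi)^{-2}\,,\\
\Cov_\mu\big(Q(c_\xi),Q(\overline{c_\zeta})\big)&=u_1(\zeta)\overline{v_2(\zeta)}\,.
\end{align*}
\end{lemma}

\begin{proof}
By Cauchy's identity, the weight of positive charges at the $x_i$ and equally many negative charges at the $y_k$ is $|\det(1/(x_i-y_k))|^2$. For bounded complex functions $f,g$, the Cauchy--Binet formula and the Fredholm expansion give
\[\EE_\mu e^{tQ(f)+t'Q(g)}=\frac{\det\big(1+(e^{-t'g}K^*e^{t'g})(e^{tf}Ke^{-tf})\big)}{\det(1+K^*K)}\,.\]
Apply $\partial_t\partial_{t'}\log$ at $t=t'=0$. Since $1-KT_-K^*=T_+$, we find
\[\Cov_\mu\big(Q(f),Q(g)\big)=\tr\big(T_-(K^*g-gK^*)T_+(fK-Kf)\big)\,.\]
For $f=c_\xi$, the last factor has the rank one kernel $c_\xi(x)c_\xi(y)$. The trace is then
\[\big\langle u_2,(K^*g-gK^*)v_1\big\rangle=\int g\,\dd\nu\,,\qquad\nu=v_1\overline{v_2}\mu^++u_1\overline{u_2}\mu^-\,.\]
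Taking $g=1$ shows that $\nu(\CC)=0$. Now take $g=c_\zeta$ and $g=\overline{c_\zeta}$, and apply Lemma \ref{lem.prod} to the two solutions in either order.
\end{proof}

\section{On the weighted Cauchy--Riemann system}\label{sec.CR}

This section is deterministic. We assume that $J$ is a lattice square such that
\begin{equation}\label{eq.J}
\{|k|\leq N\}\subset J\subset\{|k|\leq2N\}\,,\qquad N\geq2\,.
\end{equation}
We let $(v,u)$ be either solution in Notation \ref{not.vu}, with $\xi\in\partial S_0$.

\begin{theorem}\label{th.decay}
For every integer $\kappa\geq1$, there is $L_0$ such that the following holds for all integers $L\geq L_0$ and all $N\geq N_0(L,\kappa)$. Let $\rho=\lceil\log^2L\rceil$, and call $k\in J$ \emph{bad} if $Y_k>L^{1/8}$. Assume that
\begin{enumerate}[\rm (a)]
\item $Y_k\leq(L+|k|)^\kappa$ for all $k\in J$,
\item for each $|j|\leq L$, fewer than $\kappa$ bad sites satisfy $|k-j|\leq2\rho^2$.
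\end{enumerate}
Then $|v|+|u|\leq e^{-L^{1/3}}$ on $\partial S_j$ whenever $|j|=L$.
\end{theorem}

\begin{notation}
The energy measure is $\se=|v|^2\mu^++|u|^2\mu^-$. We let $\se_j=\se(D_j)$ and $\alpha=\se(\CC)$. For $|j|\geq2$, we put
\[m_j=\sup_{\partial S_j}\max(|v|,|u|)\,.\]
For $|j|\leq1$, we define $m_j$ in the same way after removing the terms with a pole at $\xi$ from \eqref{eq.ext}. Finally, for $j\in J$,
\[M_j=\max_{k\in J}\lambda^{|j-k|}Y_k^2\geq1\,,\qquad\lambda=2^{-2/9}\,.\]
\end{notation}

For the first solution, $\alpha=\langle(1+KK^*)v_1,v_1\rangle=\langle c_\xi,v_1\rangle=u_1(\xi)$. For the second, $\alpha=v_2(\xi)$ in the same way. In both cases,
\begin{equation}\label{eq.alpha}
\alpha\leq m_0\,.
\end{equation}

\subsection{Approximation by holomorphic functions}
We first show that the energy, which lives on the disks, controls the solution on the grid.

\begin{lemma}\label{lem.step}
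Let $j\in J$. Let $\hat S_j$ be the union of the $S_k$ with $|k-j|\leq3$, let $\hat\se_j=\se(\hat S_j)$, and let $\hat Y_j$ be the maximum of $Y_k$ over those $k$ in $J$. With a universal constant $C$,
\[m_j\leq\frac12\max_{|k-j|\leq3}m_k+C\mathcal R_j\,,\qquad\mathcal R_j=\hat Y_j\,\hat\se_j^{1/2}+\one_{\{|j|\leq6\}}\,.\]
\end{lemma}

\begin{proof}
The function
\[H=v-\one_{\{|j|\leq6\}}\,a\,c_\xi-\int_{\hat S_j}\frac{u(y)\mu^-(\dd y)}{\cdot-y}\]
agrees, off the disks and $\mu^+$-almost everywhere, with a function holomorphic near $\hat S_j$. On $\GG$, the integral is at most $C(\hat Y_j\hat\se_j)^{1/2}$. Moreover $|c_\xi|\leq1$ on $S_k$ for $|k|\geq2$. The maximum principle gives
\[\sup_{\hat S_j}|H|\leq\max_{|k-j|\leq3}m_k+C\mathcal R_j\,.\]
Next we estimate $H$ in $L^2(D_j,\mu^+)$. The part of the integral coming from $D_j$ is bounded through the Hilbert--Schmidt norm in \eqref{eq.Y}, and the rest is bounded pointwise. Thus
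\[\|H\|_{L^2(D_j,\mu^+)}\leq(1+Y_j^{1/2})\se_j^{1/2}+C\mu^+(D_j)^{1/2}\mathcal R_j\,.\]
Since $\mu^+(D_j)\geq1/Y_j$, some point of $D_j$ satisfies $|H|\leq C\mathcal R_j$.

The square $S_j$ has diameter $\sqrt2$ and lies at distance $3$ from $\partial\hat S_j$. Cauchy's estimate for $H'$ therefore gives
\[\sup_{S_j}|H|\leq\frac{\sqrt2}3\sup_{\hat S_j}|H|+C\mathcal R_j\,.\]
This proves the bound for $v$. For $\bar u$, exchange the roles of $\mu^+$ and $\mu^-$.
\end{proof}

\begin{lemma}\label{lem.ell}
Assume {\rm (a)} of Theorem \ref{th.decay}. Let $\tilde\se_k=\se_k+(1+\alpha)\one_{\{k=0\}}$. If $N\geq N_0(L,\kappa)$, then, with a universal constant $C$,
\[m_j^2\leq CM_j\sum_k\lambda^{|j-k|}\tilde\se_k\qquad\text{for all }|j|\leq L\,.\]
\end{lemma}

\begin{proof}
Outside the square $\bigcup_{j\in J}S_j$, the functions $v$ and $\bar u$ are holomorphic and vanish at infinity. Hence $\sup_km_k$ is attained in $J$. Lemma \ref{lem.step} and (a) then give
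\[\sup_km_k\leq C\max_{k\in J}\mathcal R_k\leq C(L+2N)^\kappa(1+\alpha)^{1/2}\,.\]
Iterating Lemma \ref{lem.step} from $j$, as long as we stay in $J$, we get
\[m_j\leq C\sum_{k\in J}2^{-|j-k|/3}\mathcal R_k+2^{-(N-|j|)/3}\sup_km_k\,.\]
For large $N$, the square of the last term is at most $\lambda^L(1+\alpha)$. The indicator functions in the $\mathcal R_k$ contribute at most $C\lambda^{|j|}$ to $m_j^2$. Finally,
\[\Big(\sum_k\lambda^{\frac32|j-k|}\hat Y_k\hat\se_k^{1/2}\Big)^2\leq\sum_k\lambda^{2|j-k|}\hat Y_k^2\,\sum_k\lambda^{|j-k|}\hat\se_k\leq CM_j\sum_k\lambda^{|j-k|}\se_k\,.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{th.decay}}
We use an exponential weight, as in \cite{CT}, chosen to be almost flat near the bad sites.

\begin{enumerate}[\rm i.]
\item By (a), $M_j\leq C_\kappa L^{2\kappa}$ for $|j|\leq L$. By \eqref{eq.alpha} and Lemma \ref{lem.ell}, $\alpha^2\leq CM_0(1+\alpha)$. Hence $\alpha\leq C_\kappa L^{2\kappa}$.

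\item Give the edge between nearest neighbors $j\sim k$ of the box $\{|j|\leq L\}$ the length $\max(M_j^{-1},M_k^{-1})\leq1$. Let $d_j$ be the resulting distance from $j$ to $\{|k|\leq2\}$, and let $t=\min_{|j|=L}d_j$. We claim that $t\geq L^{1/2}$ for large $L$.

If no bad site is within distance $\rho$ of $k$, where $|k|\leq L$, then (a) gives
\[M_k\leq\max\Big(L^{1/4},\sup_{d>\rho}\lambda^d(2L+d)^{2\kappa}\Big)=L^{1/4}\]
for large $L$. A path from $\{|k|\leq2\}$ to $\{|k|=L\}$ contains $\lfloor(L-2)/\rho^2\rfloor$ consecutive pieces, each stopped when it reaches distance $\rho^2$ from its starting point $j$. Along such a piece, $|k-j|$ takes all the values $0,\dots,\rho^2$. By (b), at most $\kappa(2\rho+1)<\rho^2$ of these values are taken within distance $\rho$ of a bad site. So each piece contains an edge of length at least $L^{-1/4}$. The claim follows.

\item Let $\tau_j=\min(d_j,t)$ in the box and $\tau_j=t$ outside. Then $|\tau_j-\tau_k|\leq2|j-k|$. Let $\chi_j=e^{\theta\tau_j}-1$, where $\theta>0$ and $e^{2\theta}\leq\lambda^{-1/2}$. Lemma \ref{lem.prod}, with $(v',u')=(v,u)$, gives
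\[\se_j=\frac1{2\pi i}\oint_{\partial S_j}v\bar u\,\dd\zeta\qquad\text{for }|j|\geq2\,.\]
Multiply by $\chi_j$ and sum. The weight vanishes for $|j|\leq2$ and is constant for $|j|\geq L$. There is no term at infinity, since $v\bar u=\mathscr O(|\zeta|^{-2})$. Therefore
\[\sum_j\chi_j\se_j\leq\frac1{2\pi}\sum_{j\sim k}|\chi_j-\chi_k|\min(m_j,m_k)^2\leq C\theta\sum_{|j|\leq L}e^{\theta\tau_j}\frac{m_j^2}{M_j}\,.\]

\item Let $\Sigma=\sum_ke^{\theta\tau_k}\tilde\se_k$. By Lemma \ref{lem.ell},
\begin{equation}\label{eq.CT}
\sum_{|j|\leq L}e^{\theta\tau_j}\frac{m_j^2}{M_j}\leq C\sum_{j,k}\lambda^{|j-k|/2}e^{\theta\tau_k}\tilde\se_k\leq C\Sigma\,.
\end{equation}
Step iii now reads $\Sigma-(1+2\alpha)\leq C\theta\Sigma$, with $C$ universal. Fixing $\theta$ small, we obtain $\Sigma\leq2(1+2\alpha)$. For $|j|=L$ we have $\tau_j=t$. So \eqref{eq.CT} and Steps i and ii give
\[m_j^2\leq C_\kappa L^{4\kappa}e^{-\theta\sqrt L}\,,\]
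which proves the theorem.\qed
\end{enumerate}

\section{Lower bounds}\label{sec.low}

For neutral $f\in\mathscr C_0^\infty(\RR^2)$, let
\[\mathcal G_\Lambda(f)=\Gamma\sg(f,f)-\Gamma^2\,\EE_\Lambda Q(\sg f)^2\,.\]
By charge symmetry, $F_\Lambda(tf)=1-\frac{t^2}2\mathcal G_\Lambda(f)+o(t^2)$. Proposition \ref{prop.comp} shows that $\mathcal G_\Lambda$ is a nonnegative quadratic form, nonincreasing in $\Lambda$. Its limit $\mathcal G$ is translation invariant, and $0\leq\mathcal G(f)\leq\Gamma\sg(f,f)$. Theorem \ref{th.main} will follow from the next statement, which bounds the charge fluctuations from below.

\begin{proposition}\label{prop.low}
Let $z=6$. There is $C>0$ such that $\mathcal G(f)\leq C\|f\|^2$ for all neutral $f\in\mathscr C_0^\infty(\RR^2)$.
\end{proposition}

\subsection{Interaction of two dipoles}
In this subsection and the next, $z=6$ and $J$ runs through the lattice squares centered at the origin.

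\begin{notation}
Fix a smooth radial function $\eta$ of integral one, supported in $\{|x|<1/4\}$. For $\xi\in\GG$, let $\eta_\xi=\eta(\cdot-\xi)$. It vanishes on every $B_j$, and $\sg\eta_\xi=\sg(\cdot,\xi)$ at distance at least $1/4$ from $\xi$. A \emph{dipole at $j$} is a function $\eta_\xi-\eta_{\xi'}$, where $\xi,\xi'$ are the endpoints of a side of $S_j$. For neutral test functions $f,f'$ vanishing on all the $B_j$, we let
\[\mathcal B_J(f,f')=2\sg(f,f')-4\,\widetilde\EE\Cov_\mu\big(Q(\sg f),Q(\sg f')\big)\,.\]
\end{notation}

For such $f$, we have $V_Jf=2\sg f$. Proposition \ref{prop.comp}(c), expanded to second order, and the law of total variance give
\begin{equation}\label{eq.GB}
0\leq\mathcal G(f)\leq2\sg(f,f)-4\,\EE'Q(\sg f)^2\leq\mathcal B_J(f,f)\leq2\sg(f,f)\,.
\end{equation}

\begin{lemma}\label{lem.dip}
If $f$ and $f'$ are dipoles at $j$ and $j'$, then
\[\limsup_{J\uparrow\ZZ^2}|\mathcal B_J(f,f')|\leq C(1+|j-j'|)^{-5}\,.\]
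\end{lemma}

\begin{proof}
By \eqref{eq.GB} and the Cauchy--Schwarz inequality, $|\mathcal B_J(f,f')|\leq C$. We may thus assume that $L=|j-j'|$ is large. We translate $j$ to the origin. When $J$ is large, its translate satisfies \eqref{eq.J} with $N$ large.
\begin{enumerate}[\rm i.]
\item The number $\mathcal B_J(f,f')$ is the double increment, along the two sides, of the real function
\[W(\xi,\zeta)=2\sg(\xi,\zeta)-4\,\widetilde\EE\Cov_\mu\big(Q(\sg(\cdot,\xi)),Q(\sg(\cdot,\zeta))\big)\,.\]
We have $\partial_\xi\sg(\cdot,\xi)=-c_\xi/2$ and $2\partial_\xi\partial_\zeta\sg(\xi,\zeta)=-(\zeta-\xi)^{-2}$. This last term is cancelled exactly by the double pole in Lemma \ref{lem.cov}:
\begin{equation}\label{eq.W}
\partial_\xi\partial_\zeta W=-\widetilde\EE\big[v_1(\zeta)\overline{u_2(\zeta)}\big]\,,\qquad
\partial_\xi\partial_{\bar\zeta}W=-\widetilde\EE\big[u_1(\zeta)\overline{v_2(\zeta)}\big]\,.
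\end{equation}
The other two mixed derivatives are the complex conjugates of these.

\item Let $f_0$ be plus or minus a first order partial derivative of $\eta_\xi$. Proposition \ref{prop.comp}(a) gives $\EE'e^{-2Q(\sg f_0)}\leq e^{\sg(f_0,f_0)}$. Up to sign, $Q(\sg f_0)$ is the real or imaginary part of $Q(c_\xi)$. Hence $\EE'|Q(c_\xi)|^4\leq C$, uniformly in $J$ and $\xi\in\GG$. By Lemma \ref{lem.cov}, both products in \eqref{eq.W} are uniformly bounded in $L^2(\widetilde\PP)$.

\item By Proposition \ref{prop.Y} and a union bound, the probability that (a) or (b) of Theorem \ref{th.decay} fails is at most
\[C\sum_{k\in\ZZ^2}(L+|k|)^{-s\kappa}+CL^2\big(C\rho^4L^{-s/8}\big)^\kappa\,.\]
We fix $\kappa$, depending only on $\Gamma$, such that this is $\mathscr O(L^{-10})$. By Step ii, this event contributes $\mathscr O(L^{-5})$ to \eqref{eq.W}. On its complement, both products are at most $e^{-2L^{1/3}}$. Integrating along the two sides ends the proof.\qedhere
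\end{enumerate}
\end{proof}

\subsection{Proof of Proposition \ref{prop.low}}
Let $\mathbb V$ be the set of vertices of the grid $\GG$. By diagonal extraction, $\mathcal B_J$ converges on all pairs of dipoles along a sequence $J\uparrow\ZZ^2$. Lemmas \ref{lem.dip} and \ref{lem.disc} apply to the limit. With \eqref{eq.GB}, they give
\begin{equation}\label{eq.lat}
\mathcal G\Big(\sum_{\xi\in\mathbb V}y_\xi\eta_\xi\Big)\leq C\sum_{\xi\in\mathbb V}y_\xi^2
\end{equation}
for every finitely supported sequence $y$ with zero sum.

Now let $f$ be any neutral test function. Let $y_\xi$ be its integral over the square $\xi+[-\frac12,\frac12]^2$, and let $\tilde f=\sum y_\xi\eta_\xi$. Then $\sum y_\xi^2\leq\|f\|^2$, and $f-\tilde f$ has mean zero on each of these squares. Poincar\'e's inequality on the squares and \eqref{eq.dual} give $\sg(f-\tilde f,f-\tilde f)\leq C\|f\|^2$. By \eqref{eq.lat},
\[\mathcal G(f)\leq2\mathcal G(\tilde f)+2\Gamma\sg(f-\tilde f,f-\tilde f)\leq C\|f\|^2\,.\]
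This proves the proposition.\qed

\subsection{Proof of Theorem \ref{th.main} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{th.main}]
Monotonicity and the upper bound are in Proposition \ref{prop.comp}. For a neutral configuration, $\sum_{i<k}q_iq_k=-n/2$. So the dilation $x\mapsto x/R$ turns the activity $z$ into $zR^{2-\Gamma/2}$. Proposition \ref{prop.low} therefore gives, for all $z>0$ and a suitable $c_\Gamma$,
\begin{equation}\label{eq.G}
\mathcal G(f)\leq2\pi\Gamma\ell^2\|f\|^2\,.
\end{equation}
By Proposition \ref{prop.comp}(b), $F_\Lambda(f)\geq F_\Lambda(2^{-k}f)^{4^k}$. The right-hand side tends to $e^{-\mathcal G_\Lambda(f)/2}$ as $k\to\infty$. It remains to let $\Lambda\uparrow\RR^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.gas}]
Take $f=\Delta w/(2\pi\Gamma)$, so that $\Gamma\sg f=-w$. Then
\[\EE_\Lambda e^{Q(w)}=e^{\|\nabla w\|^2/(4\pi\Gamma)}F_\Lambda(f)\,,\qquad\EE_\Lambda Q(w)^2=\frac{\|\nabla w\|^2}{2\pi\Gamma}-\mathcal G_\Lambda(f)\,.\]
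Applied to the real multiples of $w$, the first identity gives the convergence and (i). Replacing $w$ by $w(\cdot/R)$ preserves $\|\nabla w\|$ and divides $\|\Delta w\|$ by $R$. This gives (ii). The limiting variance is a translation invariant quadratic form bounded by $\|\nabla w\|^2/(2\pi\Gamma)$. It is thus given by a Fourier multiplier, and (iii) follows from \eqref{eq.G}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.SG}]
For fixed $\eps$ and $\Lambda$, the mean of $\cos\sqrt\beta\varphi(f)$ is the ratio $\mathsf F(f)$ of Lemma \ref{lem.Gin} for
\[\sV(f)=\beta\big\langle f,(-\Delta+m^2)^{-1}f\big\rangle\,,\qquad\sa=z\eps^{-\Gamma/2}\one_\Lambda\dd x\,.\]
Comparison with $\sa=0$ gives $\widehat G_m\leq(|p|^2+m^2)^{-1}$. On neutral measures $\sV\leq\Gamma\sg$, so $\langle\cos\sqrt\beta\varphi(f)\rangle_m\geq F(f)$ for neutral $f$. By Theorem \ref{th.main}, $\langle\varphi(f)^2\rangle_m\leq\ell^2\|f\|^2$ for such $f$. They are dense in $L^2(\RR^2)$ and $\widehat G_m$ is bounded, hence $\widehat G_m\leq\ell^2$.

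Reflection positivity and Euclidean invariance give the K\"all\'en--Lehmann representation \cite[Section 6.2]{GJ}
\[\widehat G_m(p)=\int\frac{\varrho(\dd t)}{|p|^2+t}\,,\qquad\varrho\geq0\,.\]
Our two bounds mean that $\int\varrho(\dd t)\leq1$ and $\int t^{-1}\varrho(\dd t)\leq\ell^2$. Jensen's inequality for the concave function $y\mapsto y/(1+|p|^2y)$, with $y=1/t$, gives the first estimate. The representation also shows that $G_m$ is nonnegative and radially decreasing, with integral at most $\ell^2$. This gives the other two. The uniform variance bound implies tightness, and no probability measure is invariant under a nonzero constant shift of the field.
\end{proof}

\appendix
\section{Correlation inequalities}
The monotonicity below is due to Fr\"ohlich and Park \cite{FP}, following Ginibre \cite{Gi}. The doubling inequality is of the type found by Regev and Stephens-Davidowitz \cite{RS}. We include the short proof.

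Let $\sV$ be a nonnegative quadratic form, defined either on $\mathscr M$ or on its neutral subspace. In the second case, extend it by $+\infty$. Let $\sa\geq0$ be a finite measure with bounded support. Set
\begin{equation}\label{eq.abs}
\mathsf Z(f)=\sum_{n\geq0}\frac1{n!}\sum_{q\in\{\pm1\}^n}\int e^{-\frac12\sV(f+\sum q_i\delta^\eps_{x_i})}\prod_i\sa(\dd x_i)\,,\qquad\mathsf F=\frac{\mathsf Z}{\mathsf Z(0)}\,.
\end{equation}
We assume that the integrands are continuous, as they are in our applications.

\begin{lemma}\label{lem.Gin}
We have $\mathsf F(f)\leq1$ and $\mathsf F(2f)\geq\mathsf F(f)^4$. Moreover, $\mathsf F(f)$ is nondecreasing in $\sa$ and nonincreasing in $\sV$.
\end{lemma}

\begin{proof}
Using Riemann sums, we may assume that $\sa$ has finite support. We then work in a finite-dimensional Euclidean space containing $f$ and the vectors $e_x=\delta_x^\eps$. The forms $\min_{f'}(\sV(f')+t|f-f'|^2)+|f|^2/t$ depend monotonically on $\sV$ and tend to it as $t\to\infty$. So we may assume that $\sV$ is finite and positive definite. Then $\mathsf F(f)$ is the mean of $\cos(f\cdot\vartheta)$ for the density proportional to
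\[\exp\Big(-\tfrac12\vartheta\cdot\sV^{-1}\vartheta+2\int\cos(e_x\cdot\vartheta)\,\sa(\dd x)\Big)\,.\]
In particular $\mathsf F\leq1$. Write two independent copies as $\vartheta_\pm=X\pm X'$. The density of $(X,X')$ is proportional to
\[e^{-X\cdot\sV^{-1}X}e^{-X'\cdot\sV^{-1}X'}\exp\Big(4\int\cos(e_x\cdot X)\cos(e_x\cdot X')\,\sa(\dd x)\Big)\,.\]
Expanding the exponential shows that this is a positive semidefinite kernel. Now
\begin{align*}
\cos(f\cdot\vartheta_+)-\cos(f\cdot\vartheta_-)&=-2\sin(f\cdot X)\sin(f\cdot X')\,,\\
(g\cdot\vartheta_+)^2-(g\cdot\vartheta_-)^2&=4(g\cdot X)(g\cdot X')\,.
\end{align*}
Hence $\cos(f\cdot\vartheta)$ has nonnegative covariance with $\cos(g\cdot\vartheta)$ and with $-(g\cdot\vartheta)^2$. Differentiating along segments in $\sa$ and in $\sV^{-1}$ gives the monotonicity. Finally, the Cauchy--Schwarz inequality for the kernel gives
\[\mathsf F(f)^4=\big(\EE\cos(2f\cdot X)\big)^2\leq\EE\big[\cos(2f\cdot X)\cos(2f\cdot X')\big]=\mathsf F(2f)\,.\qedhere\]
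\end{proof}

\section{A nearest neighbor integral}
The following is a weak form of an estimate of Gunson and Panta \cite{GP}.

\begin{lemma}\label{lem.nn}
If $\Lambda$ is bounded, $0<t<1$ and $A>0$, then $\int_\Lambda A^n\prod r_i^{-t}\,\dd\omega<\infty$.
\end{lemma}

\begin{proof}
Here constants depend on $\Lambda$ and $t$. Let $t'=(1+t)/2$ and $n\geq2$. We have $r_i\geq c|x_i-x_{k(i)}|$, where $x_{k(i)}$ is the nearest neighbor of $x_i$. Outside a null set, all the cycles of the map $i\mapsto k(i)$ have length two. There are at most $n^n$ such maps. For each one, integrate $\prod|x_i-x_{k(i)}|^{-t'}$ starting from the leaves of its graph. Since $2t'<2$, the result is at most $C^n$. H\"older's inequality then gives $\int_{\Lambda^n}\prod r_i^{-t}\dd x\leq C^nn^{nt/t'}$. This is summable against $(2A)^n/n!$.
\end{proof}

\section{A discrete integration lemma}

\begin{lemma}\label{lem.disc}
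Let $\mathcal B$ be a bilinear form on the finitely supported sequences on $\ZZ^2$ with zero sum. Assume that, for all $j'\sim j$ and $k'\sim k$,
\[|\mathcal B(\delta_{j'}-\delta_j,\delta_{k'}-\delta_k)|\leq(1+|j-k|)^{-5}\,.\]
Then $|\mathcal B(y,y)|\leq C\sum y_j^2$, with $C$ universal.
\end{lemma}

\begin{proof}
Suppose that the increments of a function of $j\in\ZZ^2$ are $\mathscr O((1+|j-k|)^{-d})$, with $d>1$. Summing them along the boundaries of squares centered at $k$, and along a ray, shows that the function has a limit at infinity. It differs from this limit by $\mathscr O((1+|j-k|)^{1-d})$.

Let $P_0(j,k)=\mathcal B(\delta_j-\delta_0,\delta_k-\delta_0)$. By the above, each $P_0(\cdot,k)$ has a limit at infinity. Subtracting it gives a kernel $P_1$ whose increments in $k$ are $\mathscr O((1+|j-k|)^{-4})$, with a universal constant. So each $P_1(j,\cdot)$ has a limit at infinity. Subtracting it gives $P_2(j,k)=\mathscr O((1+|j-k|)^{-3})$. Since $y$ has zero sum, $\mathcal B(y,y)=\sum P_2(j,k)y_jy_k$. Schur's test concludes the proof.
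\end{proof}

\end{document}
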